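\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\ol}{\overline}
\newcommand{\wti}{\widetilde}
\newcommand{\db}{\bar\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\s}{\mathrm{s}}
\DeclareMathOperator{\ca}{cap}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ima}{Im}
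\DeclareMathOperator{\sgn}{sgn}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Rakhmanov's Theorem for Curves and Arcs]{Rakhmanov's Theorem and the Isospectral Torus\\ for Systems of Curves and Arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\bbC$ be a finite union of disjoint $C^{2+}$ Jordan arcs and closed Jordan regions. Let $\mu$ be a measure on $K$ whose density with respect to arc length on $\partial K$ is positive almost everywhere. We prove that the Hessenberg matrix of $\mu$ approaches an isospectral torus built from the character automorphic Hardy spaces of the complement of $K$. For connected $K$, it follows that the ratio of consecutive orthonormal polynomials converges to the exterior conformal map. This takes the theorem of Rakhmanov, and its extensions by Denisov and Remling, from lines and circles to Widom's systems of curves and arcs. The proof replaces the recurrence relation by a trace inequality.
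\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let
\begin{equation}
K=K_1\cup\cdots\cup K_{\ell+1}\subset\bbC
\end{equation}
be a union of disjoint compact sets, each either a Jordan arc or the closure of a Jordan region. We assume throughout that the arcs and the boundaries of the regions have regular parametrizations of class $C^{2+\alpha}$ for some $0<\alpha<1$. This is the setting of Widom \cite{Widom}. The finite gap sets of Christiansen--Simon--Zinchenko \cite{CSZ} are the case where every $K_j$ is a real interval.

Let $\mu$ be a probability measure on $K$, and write
\begin{equation}
d\mu=w\,ds+d\mu_\s
\end{equation}
where $ds$ is arc length on $\partial K$ and $\mu_\s$ is singular with respect to it. Any mass in the interior of $K$ is part of $\mu_\s$. We study the measures that obey
\begin{equation}\label{ET}
w>0\quad\text{almost everywhere on }\partial K
\end{equation}
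Let $p_n(z)=\kappa_nz^n+\cdots$, $\kappa_n>0$, be the orthonormal polynomials. The \emph{Hessenberg matrix} of $\mu$ is
\begin{equation}
M_{ij}=\int z\,p_j\,\ol{p_i}\,d\mu\qquad\qquad M_{n,n-1}=\kappa_{n-1}/\kappa_n\equiv a_n
\end{equation}
For $K\subset\bbR$, it is the Jacobi matrix. A \emph{right limit} of $M$ is an entrywise limit of $(M_{n+i,n+j})_{i,j\in\bbZ}$ along a sequence $n\to\infty$.

Of the three classical kinds of asymptotics for $p_n$, two have long been available on such sets.

\smallskip
\noindent{\bf (a) Root asymptotics.} Condition \eqref{ET} implies that $(a_1\cdots a_n)^{1/n}$ tends to the logarithmic capacity, $\ca(K)$; see Stahl--Totik \cite{StT}.

\smallskip
\noindent{\bf (b) Szeg\H{o} asymptotics.} For weights on $\partial K$ that obey the Szeg\H{o} condition, Widom \cite{Widom} found the asymptotics of $p_n$ itself.

\smallskip
\noindent{\bf (c) Ratio asymptotics.} Rakhmanov \cite{Rakh} proved that \eqref{ET} alone gives convergence of $p_{n+1}/p_n$ on a circle or an interval; see also M\'at\'e--Nevai--Totik \cite{MNT}. Bello--L\'opez \cite{BL} treated a circular arc, and Denisov \cite{Den} allowed mass points outside an interval. With several intervals the ratio has no limit in general. Instead, as \cite{CSZ} emphasizes, the right limits should lie in an isospectral torus. This was proven for periodic spectra by Damanik--Killip--Simon \cite{DKS} and for all finite gap sets by Remling \cite{Rem}. For the circle analog, see Breuer--Ryckman--Zinchenko \cite{BRZ}.

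\smallskip
Every result in (c) rests on the three-term recurrence or the Szeg\H{o} recursion, and neither exists on other curves. In the plane, Saff--Stylianopoulos \cite{SaSt} and Simanek \cite{Sim2} relate ratio asymptotics to the right limits of $M$. Simanek \cite{Sim1} obtained ratio asymptotics along a subsequence of density one for regular measures on the closed disk. We know of no earlier theorem that derives ratio asymptotics from \eqref{ET} on any curve or arc not contained in a line or circle. Our goal is to prove one for every $K$ as above.

We first describe the torus. Let $\Omega=\bbC\cup\{\infty\}\setminus K$. Let $\Sigma=\Sigma_1\cup\cdots\cup\Sigma_{\ell+1}$ be its boundary, with the two sides of each arc counted separately, oriented counterclockwise around $K$. Let $\rho$ be harmonic measure on $\Sigma$ and $g$ the Green's function, both with respect to $\infty$. With $^*$ denoting harmonic conjugation, put
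\begin{equation}
\Phi=\exp(g+ig^*)\qquad\qquad \Phi(z)=z/\ca(K)+O(1)\ \text{ near }\infty
\end{equation}
The characters of the fundamental group of $\Omega$ form an $\ell$-dimensional torus, $\Gamma^*$. The function $\Phi$ is multivalued, with a character $\chi_0$ that takes the value $e^{2\pi i\rho(\Sigma_j)}$ on a loop around $K_j$.

For $\chi\in\Gamma^*$, let $H^2(\chi)$ be the Hardy space of multivalued analytic functions on $\Omega$ with character $\chi$, with the norm of $L^2(\rho)$. Values at $\infty$ refer to a fixed branch. Let $k_\chi$ be the unit vector in $H^2(\chi)$ that is positive at $\infty$ and orthogonal to all functions vanishing there. Define
\begin{equation}\label{torus}
e_j^\chi=\Phi^j\,k_{\chi\chi_0^{-j}}\qquad\qquad M^\chi_{ij}=\int_\Sigma z\,e_j^\chi\,\ol{e_i^\chi}\,d\rho\qquad (i,j\in\bbZ)
\end{equation}
The $e_j^\chi$ are orthonormal, and $M^\chi$ is a two-sided Hessenberg matrix. Shifting its indices by one replaces $\chi$ by $\chi\chi_0^{-1}$. We call $\calT_K=\{M^\chi\}_{\chi\in\Gamma^*}$ the \emph{isospectral torus} of $K$. For $K\subset\bbR$, \eqref{torus} is the Sodin--Yuditskii model \cite{SY} of the torus studied in \cite{CSZ}.

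\begin{theorem}\label{T1}
Let $\mu$ be supported in $K$ and obey \eqref{ET}. Every sequence $n\to\infty$ has a subsequence along which, for some $\chi\in\Gamma^*$,
\begin{equation}\label{main}
\int f\,p_{n+j}\,\ol{p_{n+i}}\,d\mu\to\int_\Sigma f\,e_j^\chi\,\ol{e_i^\chi}\,d\rho
\end{equation}
for all continuous $f$ and all $i,j\in\bbZ$. In particular, every right limit of $M$ lies in $\calT_K$.
\end{theorem}

\begin{theorem}\label{T2}
Under the same hypotheses:
\begin{enumerate}
\item[(i)] Along a subsequence for which \eqref{main} holds, $p_{n+1}/p_n\to e_1^\chi/e_0^\chi$ locally uniformly on $\bbC\setminus K$ with at most $\ell$ points removed.
\item[(ii)] For large $n$, a given compact subset of $\bbC\setminus K$ contains at most $\ell$ zeros of $p_n$.
\item[(iii)] $\int\abs{p_n}^2\,d\mu_\s\to0$.
\item[(iv)] If $q\rho(\Sigma_j)\in\bbZ$ for all $j$, with $q$ a positive integer, then $p_{n+q}/p_n\to\Phi^q$ locally uniformly outside the convex hull of $K$.
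\end{enumerate}
\end{theorem}

When $K$ is connected, the torus is a point and $e_j=\Phi^j$. We obtain Rakhmanov's theorem in its original form.

\begin{corollary}\label{C3}
Let $K$ be a single arc or a single closed region, and let $\mu$ be as above. Then
\begin{equation}
a_n\to\ca(K)\qquad\qquad \frac{p_{n+1}(z)}{p_n(z)}\to\Phi(z)
\end{equation}
locally uniformly on $\bbC\setminus K$, and $\abs{p_n}^2d\mu$ converges weakly to the equilibrium measure of $K$.
\end{corollary}

Mass points outside $K$ can also be allowed, with no condition on their masses or on how fast they converge.

\begin{theorem}\label{T4}
Let $X\subset\bbC\setminus K$ be a bounded set that accumulates only at endpoints, $z_i$, of the arcs. Suppose that for some $c>0$, all but finitely many $x\in X$ obey $\dist(x,K)\geq c\min_i\abs{x-z_i}$. Then Theorem~\ref{T1} holds for measures supported in $K\cup X$.
\end{theorem}

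The last condition is automatic when $K\cup X\subset\bbR$. So Theorem~\ref{T4} contains the Denisov--Rakhmanov--Remling theorem for finite gap sets. Our method does not handle corners.

The main idea is easiest to see for $K=\ol\bbD$. Let $P_n$ project onto the polynomials of degree less than $n$. Since $\abs z\leq1$, the operator $\Delta=P_{n+1}-zP_n\bar z$ is nonnegative, and $\jap{\Delta p_n,p_n}=1-a_n^2$. By \eqref{ET}, the functions $u_k=z^k(2\pi w)^{-1/2}$, set to zero on a carrier of $\mu_\s$, are orthonormal in $L^2(\mu)$. Let $Q$ project onto the span of $\{u_j\}_{j>k}$. Then $\bar zQz-Q$ projects onto $u_k$, so cyclicity of the trace gives
\begin{equation}
\norm{(1-Q)p_n}^2+\tr(Q\Delta)=1-\norm{P_nu_k}^2
\end{equation}
Both terms on the left are nonnegative, and it follows that
\[
1-a_n^2\leq2\dist(u_k,\Ran P_n)^2
\]
The right side is small if first $k$ and then $n$ is large. This proves Rakhmanov's theorem without any recursion.

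Pairing a finite rank projection with a Hardy projection under the trace is an idea from Voiculescu's work \cite{Voi} on trace class quasidiagonality. Related obstructions to a.c.\ spectrum are due to Dombrowski \cite{Dom} and Simon--Spencer \cite{SiSp}. What we add is the use of the case of equality. Our function theory owes much to \cite{Widom,SY}, and we estimate Faber functions by pseudoanalytic extension, following Dyn'kin \cite{Dyn}.

In Section~\ref{s2}, we lift $\mu$ to a two-sheeted surface on which the arcs become closed curves. Section~\ref{s3} constructs a substitute for the multiplier $z$ used above, and Section~\ref{s4} proves the trace inequality. In Section~\ref{s5}, we identify the right limits and prove Theorem~\ref{T1}. Sections~\ref{s6} and \ref{s7} contain the proofs of Theorems~\ref{T2} and \ref{T4}.

\section{The Two-Sheeted Surface}\label{s2}

Let $z_1,\dots,z_{2s}$ be the endpoints of the arcs, and let $\calS$ be the compact Riemann surface of
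\begin{equation}
y^2=\prod_{i=1}^{2s}(z-z_i)
\end{equation}
If there are no arcs, $\calS$ is a pair of disjoint spheres on which $y=\pm1$. Let $\sigma$ be the involution $y\mapsto-y$. Let $\infty_\pm$ be the points over $\infty$, and put $\calS_0=\calS\setminus\{\infty_\pm\}$. Distances and areas on $\calS$ refer to a fixed smooth, $\sigma$-invariant, conformal metric.

Since $y$ has single-valued branches off the arcs, two disjoint copies of $\Omega$ lie in $\calS$. We identify $\Omega$ with the one containing $\infty_+$. Its boundary in $\calS$ is $\Sigma$. The preimage, $\wti K$, of $K$ consists of the closed curve $\Sigma_j$ over each arc and of two copies of each region. We call the copy bounded by $\Sigma_j$ \emph{upper} and the other \emph{lower}.

The curves $\Sigma_j$ are of class $C^{2+\alpha}$. Only the branch points need checking. There, write the arc as $z-z_i=x\,r(x)^2$, $x\geq0$, so that $r\in C^{1+\alpha}$ and $xr''\in C^\alpha$. In the coordinate $\sqrt{z-z_i}$, the curve is $\tau\mapsto\tau r(\tau^2)$. Its second derivative is $\tau(6r'+4xr'')$, evaluated at $x=\tau^2$, and this is H\"older continuous of order $\alpha$.

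Let $\wti\mu$ be the $\sigma$-invariant measure on $\wti K$ that projects to $\mu$, and let $\calH=L^2(\wti\mu)$. Inner products are linear in the first factor, and bounded functions act on $\calH$ by multiplication. The involution $\sigma$ is unitary on $\calH$, and its even subspace is $L^2(\mu)$.

Let $\calL(m,n)$ be the space of meromorphic functions on $\calS$ whose only poles are at $\infty_+$ and $\infty_-$, of orders at most $m$ and $n$. The even functions in $\calL(n,n)$ are the polynomials in $z$ of degree at most $n$. By \eqref{ET}, $\calL(m,n)$ embeds in $\calH$. Let $P_{m,n}$ be the orthogonal projection onto it, and write $P^\perp=1-P$ for any projection $P$.

By the Riemann--Roch theorem, for large $m$ and $n$, raising either index by one raises the dimension by one. Pick a unit vector
\begin{equation}
\varphi_{m,n}\in\calL(m,n)\ominus\calL(m-1,n)
\end{equation}
Limits in $(m,n)$ always mean $\min(m,n)\to\infty$. In this limit, $P_{m,n}$ converges strongly to the projection, $P_\infty$, onto the closure of the polynomials in $z$ and $y$. In particular, $\varphi_{m,n}\to0$ weakly.

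\begin{lemma}\label{L2.1}
$\Ran P_\infty$ contains every function that is continuous on $\wti K$ and analytic in its interior.
\end{lemma}

\begin{proof}
Mergelyan's theorem handles the even part. The odd part vanishes at the branch points, so it is a uniform limit of odd functions that vanish near them. Each of those is $y$ times an even function.
\end{proof}

Finally, for $r\in\bbZ$, let $\calA_r$ be the space of functions analytic on $\Omega\setminus\{\infty\}$, $C^1$ up to $\Sigma$, and $O(z^r)$ at $\infty$. As operators on $\calH$, they are taken to be zero off $\Sigma$.

\section{Faber Functions and Trace Class Bounds}\label{s3}

We need a function that has modulus exactly one on $\Sigma$ and that raises the degree by $L$, up to an error of small trace norm. We begin with a Cauchy kernel on $\calS$.

\begin{lemma}\label{L3.1}
There are an integer, $N\geq0$, and a kernel, $\calC(\zeta,\lambda)$, on $\calS_0\times\calS_0$, which is a function in $\zeta$ and a differential in $\lambda$, such that:
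\begin{enumerate}
\item[(i)] $\calC$ is analytic off the diagonal. Near the diagonal, in a local coordinate, it is $d\lambda/(\lambda-\zeta)$ plus an analytic term.
\item[(ii)] $\calC(\,\cdot\,,\lambda)$ is regular at $\infty_-$ and has a pole of order at most $N$ at $\infty_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel
\[
\frac{y(\zeta)+y(\lambda)}{2y(\lambda)}\,\frac{dz(\lambda)}{z(\lambda)-z(\zeta)}
\]
obeys (i) and is $O(z(\zeta)^{s-1})$ at $\infty_\pm$. Its principal part at $\infty_-$ has the form $\sum_{i=1}^{s-1}z(\zeta)^i\eta_i(\lambda)$, with differentials $\eta_i$ analytic on $\calS_0$. For $N$ large, the Riemann--Roch theorem provides $\phi_i\in\calL(N,i)$ with principal part $z^i$ at $\infty_-$. Subtract $\sum_i\phi_i(\zeta)\eta_i(\lambda)$.
\end{proof}

For a bounded $(0,1)$-form, $\eta$, of compact support in $\calS_0$, put
\[
\calC\eta=\frac1{2\pi i}\iint\calC(\,\cdot\,,\lambda)\wedge\eta(\lambda)
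\]
By the Cauchy--Pompeiu formula, $\db\calC\eta=\eta$. By Stokes' theorem, $\calC\db u=u$ for Lipschitz $u$ of compact support in $\calS_0$. The function $\calC\eta$ behaves at $\infty_\pm$ as in (ii).

\begin{lemma}\label{L3.2}
For Lipschitz $u$ supported in a fixed compact subset of $\calS_0$,
\begin{equation}\label{peller}
\norm{P_{m,n}^\perp\,u\,P_{m,n}}_1\leq C\iint\frac{\abs{\db u(\lambda)}}{\dist(\lambda,\supp\wti\mu)}
\end{equation}
where $\norm{\cdot}_1$ is the trace norm and $C$ is independent of $m$ and $n$.
\end{lemma}

\begin{proof}
Multiplication by $\calC(\,\cdot\,,\lambda)$ maps $\{\psi\in\calL(m-N,n)\mid\psi(\lambda)=0\}$ into $\calL(m,n)$. So $P_{m,n}^\perp\calC(\,\cdot\,,\lambda)P_{m,n}$ has rank at most $N+1$. Its norm is at most $C/\dist(\lambda,\supp\wti\mu)$. Now integrate, using $u=\calC\db u$.
\end{proof}

Fix $0<\beta<\alpha$.

\begin{proposition}\label{P3.3}
There are an infinite set, $\calN$, of positive integers and functions, $T_L$, on $\wti K$, for $L\in\calN$, with the following properties. Limits in $L$ are taken along $\calN$.
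\begin{enumerate}
\item[(i)] $\abs{T_L}\leq1$. On $\Sigma$, $T_L$ is of class $C^{1+\beta}$, has modulus one, and has total winding number $L$.
\item[(ii)] $\veps_L\equiv\limsup_{m,n}\norm{P_{m,n}^\perp T_LP_{m-L,n}}_1$ tends to $0$ as $L\to\infty$.
\item[(iii)] For each $h\in\calA_r$, there are $f_L\in\calL(L+r,0)$, uniformly bounded on $\wti K$, with $f_L\ol{T_L}\to h$ uniformly on $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: A single-valued substitute for $\Phi^L$.} Let $\omega_j$ be the harmonic function on $\Omega$ that equals $1$ on $\Sigma_j$ and $0$ on the rest of $\Sigma$. The matrix of periods of $\omega_1^*,\dots,\omega_\ell^*$ around $K_1,\dots,K_\ell$ is invertible. The period of $g^*$ around $K_j$ is $2\pi\rho(\Sigma_j)$.

By Dirichlet's theorem, there is an infinite set $\calN$ along which all $L\rho(\Sigma_j)$ tend to $0$ modulo $1$. So we can pick real $c_j=c_j(L)\to0$ for which
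\begin{equation}
\Theta_L=\exp\Bigl(L(g+ig^*)+\sum_{j=1}^\ell c_j(\omega_j+i\omega_j^*)\Bigr)
\end{equation}
is single-valued. This function has a pole of order $L$ at $\infty$ and no other zeros or poles. Hence its total winding number on $\Sigma$ is $L$. On $\Sigma_j$, it has modulus $e^{c_j}$, where $c_{\ell+1}=0$.

\smallskip
\emph{Step 2: The Faber function.} By Kellogg's theorem, $g$, the $\omega_j$, and their conjugates are $C^{2+\alpha}$ up to $\Sigma$. Extend them in this class across $\Sigma$, keeping the periods, to a collar so thin that it avoids the lower regions and $\infty_-$. Let $d$ be the distance to $\ol\Omega$. By Hopf's lemma, we may suppose that $g\leq-cd$ on the collar, with $c>0$.

The $\db$ derivatives of the extensions of $g+ig^*$ and $\omega_j+i\omega_j^*$ are $C^{1+\alpha}$ and vanish on $\ol\Omega$. So they are $O(d^{1+\alpha})$ and their gradients are $O(d^\alpha)$. Multiplying by a fixed cutoff, we extend $\Theta_L$ to all of $\calS$, with the value zero beyond the collar. Outside $\Omega$, we have $\abs{\Theta_L}\leq Ce^{-cLd}$ and
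\begin{equation}\label{dbar}
\abs{\db\Theta_L}\leq CLd^{1+\alpha}e^{-cLd}\qquad \abs{\nabla\db\Theta_L}\leq C(Ld^\alpha+L^2d^{1+\alpha})e^{-cLd}
\end{equation}
These two quantities are $O(L^{-\alpha})$ and $O(L^{1-\alpha})$. By interpolation, $\norm{\db\Theta_L}_{C^\beta}\leq CL^{\beta-\alpha}$.

Put $v_L=\calC\db\Theta_L$ and $F_L=\Theta_L-v_L$. For $L\geq N$, we have $F_L\in\calL(L,0)$. The H\"older estimate for the Cauchy transform gives
\begin{equation}
\norm{v_L}_{C^{1+\beta}}\leq CL^{\beta-\alpha}
\end{equation}
on a neighborhood of $\wti K$. So $F_L$ is uniformly bounded on $\wti K$ and tends to $0$ on the lower regions. On $\Sigma$, integrating first over the curves where $d$ is constant, we get from \eqref{dbar} that
\[
\abs{v_L}\leq C\int_0^1Lx^{1+\alpha}e^{-cLx}\log(2/x)\,dx\leq CL^{-1-\alpha}\log L
\]
Also $\norm{1/\Theta_L}_{C^{1+\beta}(\Sigma)}\leq CL^{1+\beta}$. The product rule in H\"older spaces yields
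\begin{equation}\label{small}
\norm{v_L/\Theta_L}_{C^{1+\beta}(\Sigma)}\leq C\bigl(\norm{v_L}_{C^{1+\beta}}+L^{1+\beta}\norm{v_L}_{L^\infty(\Sigma)}\bigr)\to0
\end{equation}
Since $\abs{F_L}=e^{c_j}\abs{1-v_L/\Theta_L}$ on $\Sigma_j$, it follows that $\log\abs{F_L}\to0$ in $C^{1+\beta}(\Sigma)$.

\smallskip
\emph{Step 3: Correcting the modulus.} Define $O_L$ on $\wti K$ as follows.
\begin{itemize}
\item Over each arc, $O_L=1/\abs{F_L}$.
\item On each upper region, $O_L$ is the outer function with boundary modulus $1/\abs{F_L}$ that is positive at a fixed interior point.
\item On each lower region, $O_L=1$.
\end{itemize}
By the theorems of Kellogg and Privalov, $O_L\to1$ in $C^{1+\beta}$. Put $T_L=O_LF_L$. After discarding finitely many $L$, (i) holds by \eqref{small} and the maximum principle.

By Whitney's extension theorem, $O_L-1$ is the restriction to $\wti K$ of a function $u_L$, with support in a fixed compact subset of $\calS_0$, such that $\norm{u_L}_{C^{1+\beta}}\to0$ and $\db u_L=0$ on $\wti K$. (Over an arc, we prescribe $\db u_L=0$ and take $\partial u_L$ to be the complex derivative along the curve.) Therefore
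\begin{equation}\label{usmall}
\iint\frac{\abs{\db u_L}}{\dist(\,\cdot\,,\wti K)}\leq C\norm{u_L}_{C^{1+\beta}}\iint\dist(\,\cdot\,,\Sigma)^{\beta-1}\to0
\end{equation}
Since $F_L\calL(m-L,n)\subset\calL(m,n)$,
\[
P_{m,n}^\perp T_LP_{m-L,n}=(P_{m,n}^\perp u_LP_{m,n})\,F_LP_{m-L,n}
\]
Thus (ii) follows from Lemma~\ref{L3.2} and \eqref{usmall}.

\smallskip
\emph{Step 4: Proof of} (iii). Extend $h$ across $\Sigma$ as a $C^1$ function. Then $\db h$ is continuous and vanishes on $\Sigma$, so $\db(h\Theta_L)\to0$ uniformly. For large $L$, the function
\[
f_L=h\Theta_L-\calC\db(h\Theta_L)
\]
lies in $\calL(L+r,0)$, and $f_L-h\Theta_L\to0$ uniformly on $\wti K$. Finally, $\Theta_L\ol{T_L}\to1$ uniformly on $\Sigma$.
\end{proof}

\section{The Trace Inequality}\label{s4}

Parametrize each $\Sigma_j$, in the positive direction, by $t\in\bbR/2\pi\bbZ$. For a region, let $e^{it}$ be the boundary value of a conformal map onto $\bbD$. Over an arc, let $t$ be proportional to length and vanish at a branch point, so that $\sigma$ acts by $t\mapsto-t$.

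Let $\wti w\,dt$ be the absolutely continuous part of $\wti\mu$ on $\Sigma$, and let $\calH_\ac=L^2(\wti w\,dt)\subset\calH$. By \eqref{ET}, $f\mapsto f\sqrt{\wti w}$ is a unitary map of $\calH_\ac$ onto $L^2(\Sigma,dt)$. This is the only essential use of \eqref{ET}. Under this identification, let $Q_k$ be the projection onto the frequencies greater than $k$ on each $\Sigma_j$. Extend it by zero to $\calH_\ac^\perp$, and put $Q=Q_0$.

\begin{lemma}\label{L4.1}
\leavevmode
\begin{enumerate}
\item[(i)] $Q\sigma Q=0$.
\item[(ii)] If $f$ is bounded on $\wti K$ and its restriction to $\Sigma$ is continuous, then $[f,Q]$ is compact.
\item[(iii)] For $T=T_L$, the operator $T^*Q_kT-Q_k$ is trace class, and
\begin{equation}\label{flux}
\lim_{k\to\infty}\,\lim_{m,n}\,\tr\bigl((T^*Q_kT-Q_k)P_{m,n}\bigr)=L
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Over an arc, $\sigma$ reverses the frequencies. Over a region, it exchanges the upper and lower copies. This gives (i). Part (ii) is the compactness of Hankel operators with continuous symbols.

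Since $T$ is $C^{1+\beta}$ on $\Sigma$, $[Q,T]$ is trace class \cite{Pel}. So is $D=T^*QT-Q$. It is a difference of projections, so its trace is a Fredholm index \cite{ASS}, in this case the winding number, $L$. Moreover, $T^*Q_kT-Q_k=e^{ikt}De^{-ikt}$. The inner limit in \eqref{flux} is therefore $L-\tr(P_\infty^\perp e^{ikt}De^{-ikt})$.

It remains to show that $P_\infty^\perp e^{ikt}f\to0$ for $f\in\calH_\ac$. By density in $L^2(\Sigma,\wti\mu)$, we may instead take $f$ to be a trigonometric polynomial on one $\Sigma_j$ and zero elsewhere. Over an arc, $e^{ikt}f\in\Ran P_\infty$ by Lemma~\ref{L2.1}. For a region and large $k$, $e^{ikt}f$ extends analytically to the upper copy, and the extension is in $\Ran P_\infty$. These extensions are uniformly bounded and tend to zero in the interior. So their distance in $\calH$ from $e^{ikt}f$ tends to zero.
\end{proof}

The next result is the heart of the paper.

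\begin{theorem}\label{T4.2}
We have $\norm{(1-Q)\varphi_{m,n}}\to0$. Moreover, for each $L\in\calN$,
\begin{equation}\label{down}
\limsup_{m,n}\,\norm{P_{m-L,n}^\perp T_L^*\varphi_{m,n}}^2\leq4\veps_L
\end{equation}
\end{theorem}

\begin{proof}
Write $T=T_L$, $P=P_{m-L,n}$, $P'=P_{m,n}$, and $\varphi=\varphi_{m,n}$. The projection $\Pi=P'-P$ has rank $L$, and its range contains $\varphi$. Put
\[
S=P'TP\qquad\qquad\Delta=P'-SS^*
\]
Since $T$ is a contraction, $0\leq\Delta\leq1$. For $k\geq0$, consider the nonnegative numbers
\[
A=\tr((1-Q_k)\Pi)\qquad\qquad B=\tr(Q_k\Delta)
\]
We have $\norm{TPT^*-SS^*}_1\leq2\norm{(P')^\perp TP}_1$. Hence
\begin{align}
A+B&=L-\tr\bigl(Q_k(SS^*-P)\bigr)\notag\\
&\leq L-\tr\bigl((T^*Q_kT-Q_k)P\bigr)+2\norm{(P')^\perp TP}_1
\end{align}
By \eqref{flux},
\begin{equation}\label{AB}
\limsup_{k\to\infty}\,\limsup_{m,n}\,(A+B)\leq2\veps_L
\end{equation}

Since $Q_k\leq Q$, we have $\norm{(1-Q)\varphi}^2\leq\norm{(1-Q_k)\varphi}^2\leq A$. As $\veps_L$ is arbitrarily small, the first claim follows. For the second, $S^*\varphi=PT^*\varphi$, so
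\[
\norm{P^\perp T^*\varphi}^2\leq1-\norm{PT^*\varphi}^2=\norm{\Delta^{1/2}\varphi}^2
\]
Splitting $\varphi$ with $Q_k$ gives $\norm{\Delta^{1/2}\varphi}\leq\sqrt B+\sqrt A$. So the right side is at most $2(A+B)$, and \eqref{AB} implies \eqref{down}.
\end{proof}

We now return to polynomials. Put $\xi_n=\varphi_{n,n}$. Here and below, $o(1)$ refers to the norm of $\calH$ when applied to vectors.

\begin{proposition}\label{P4.3}
With a suitable choice of the phase of $\xi_n$,
\begin{equation}\label{split}
p_n=\tfrac1{\sqrt2}\,(\xi_n+\sigma\xi_n)+o(1)
\end{equation}
For $f$ as in Lemma~\ref{L4.1}{\rm(ii)} and fixed $i,j$,
\begin{equation}\label{cross}
\jap{f\xi_{n+j},\sigma\xi_{n+i}}\to0
\end{equation}
For $h\in\calA_r$,
\begin{equation}\label{triang}
\dist\bigl(h\xi_n,\calL(n+r,n+r)\bigr)\to0
\end{equation}
\end{proposition}

\begin{proof}
Since $\xi_n\to0$ weakly, Theorem~\ref{T4.2} and Lemma~\ref{L4.1}(ii) give
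\begin{equation}\label{inQ}
f\xi_n=Qf\xi_n+o(1)
\end{equation}
With $Q\sigma Q=0$, this proves \eqref{cross}. The vector $\xi_n+\sigma\xi_n$ is even, lies in $\calL(n,n)$, and is orthogonal to $\calL(n-1,n-1)$. So it is a multiple of $p_n$. Its norm tends to $\sqrt2$ by \eqref{cross}, and \eqref{split} follows.

For \eqref{triang}, take $f_L$ from Proposition~\ref{P3.3}(iii). The vector $f_LP_{n-L,n}T_L^*\xi_n$ lies in $\calL(n+r,n)$. Its distance from $h\xi_n$ is at most
\begin{equation}\label{three}
\norm{(h-f_L\ol{T_L})\xi_n}+\norm{f_LP_{n-L,n}^\perp T_L^*\xi_n}
\end{equation}
The norm of $\xi_n$ off $\Sigma$ tends to zero. So, by \eqref{down}, the $\limsup$ of \eqref{three} is at most
\[
\sup_\Sigma\abs{h-f_L\ol{T_L}}+2\sqrt{\veps_L}\,\sup_{\wti K}\abs{f_L}
\]
Letting $L\to\infty$, we get $\dist(h\xi_n,\calL(n+r,n))\to0$. This suffices if $r\geq0$.

If $r<0$, then $\calL(n+r,n)\ominus\calL(n+r,n+r)$ has the orthonormal basis $\{\sigma\varphi_{m,n+r}\}_{n+r<m\leq n}$. By Theorem~\ref{T4.2}, \eqref{inQ}, and $Q\sigma Q=0$, each of these $\abs r$ vectors is asymptotically orthogonal to $h\xi_n$.
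\end{proof}

\section{The Isospectral Torus}\label{s5}

In this section, we prove Theorem~\ref{T1}. By a diagonal argument, pass to a subsequence along which the limits
\begin{equation}
\nu_{ij}=\lim\,\xi_{n+j}\,\ol{\xi_{n+i}}\,d\wti\mu\qquad\qquad\hat a_j=\lim a_{n+j}
\end{equation}
exist for all $i,j\in\bbZ$, the first in the weak sense. By Theorem~\ref{T4.2}, the $\nu_{ij}$ are supported on $\Sigma$. They form a positive semidefinite matrix of measures, and each $\nu_{jj}$ has mass one. By \eqref{split} and \eqref{cross},
\begin{equation}\label{push}
\int f\,p_{n+j}\,\ol{p_{n+i}}\,d\mu\to\int_\Sigma f\,d\nu_{ij}
\end{equation}
for continuous $f$ on $K$. We must find $\chi$ with $d\nu_{ij}=e_j^\chi\,\ol{e_i^\chi}\,d\rho$.

\begin{lemma}\label{L5.1}
If $h\in\calA_r$ and $i>j+r$, then $\int h\,d\nu_{ij}=0$. If $h\in\calA_{-1}$, then
\begin{equation}\label{lead}
\hat a_j\int h\,d\nu_{j-1,j}=(zh)(\infty)
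\end{equation}
In particular, $\hat a_j>0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{triang}, since $\xi_m\perp\calL(m-1,m-1)$. It implies that $\int h\,d\nu_{jj}=h(\infty)$ for $h\in\calA_0$.

Let $h\in\calA_{-1}$ and $m=n+j$. By \eqref{triang}, $h\xi_m=\psi+o(1)$ for some $\psi\in\calL(m-1,m-1)$. The even part of $\psi$ is a polynomial of degree less than $m$, so $\jap{z\psi,p_m}=a_m\jap{\psi,p_{m-1}}$. By \eqref{split} and \eqref{cross}, this becomes in the limit
\[
\int zh\,d\nu_{jj}=\hat a_j\int h\,d\nu_{j-1,j}
\]
The left side is $(zh)(\infty)$.
\end{proof}

Recall that $\Omega$ is conformally equivalent to a domain bounded by circles, and that the map is $C^1$ up to $\Sigma$. In particular, $\calA_0$ is dense in the algebra of functions analytic on $\Omega$ and continuous up to $\Sigma$. Function theory near $\Sigma$ is understood in this model. We use the F.~and M.~Riesz theorem in the following form \cite{Roy,Fis}: a measure on $\Sigma$ that annihilates this algebra is the boundary value of an analytic differential of class $H^1$ on $\Omega$.

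\begin{lemma}\label{L5.2}
There are functions, $H_{ij}$, analytic on $\Omega\setminus\{\infty\}$ and $O(z^{j-i-1})$ at $\infty$, with
\begin{equation}\label{diff}
d\nu_{ij}=\frac1{2\pi i}\,H_{ij}\,dz\quad\text{on }\Sigma
\end{equation}
The differentials $H_{ij}\,dz$ continue analytically across $\Sigma$. Near $\infty$,
\begin{equation}\label{Hlead}
H_{jj}=z^{-1}+O(z^{-2})\qquad\qquad H_{j-1,j}=\hat a_j^{-1}+O(z^{-1})
\end{equation}
Moreover, $H_{00}$ has at most $\ell$ zeros in $\Omega\setminus\{\infty\}$.
\end{lemma}

\begin{proof}
Let $r=i-j-1$. By Lemma~\ref{L5.1}, $\nu_{ij}$ annihilates $\calA_r$. On $\calA_0$, it therefore acts as a finite combination of Taylor coefficients at $\infty$. These functionals are given by integration against the differentials $d\Phi/\Phi$ and $z^k\,dz$, $k\geq0$. After subtracting a combination of them, we can apply the F.~and M.~Riesz theorem. This gives \eqref{diff}, with $H_{ij}\,dz$ of class $H^1$ near $\Sigma$.

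For $h\in\calA_{r'}$ and any $r'$, $\int h\,d\nu_{ij}$ is now the coefficient of $1/z$ in $hH_{ij}$ at $\infty$. So Lemma~\ref{L5.1} gives the stated order at $\infty$ and \eqref{Hlead}.

Since $\nu_{ji}=\ol{\nu_{ij}}$, the reflection principle for $H^1$ functions continues $H_{ij}\,dz$ to a meromorphic differential on the Schottky double of $\Omega$. Its only possible poles are $\infty$ and its mirror image. The double has genus $\ell$, and $H_{00}\,dz$ has two simple poles. So it has $2\ell$ zeros, placed symmetrically with respect to $\Sigma$.
\end{proof}

\begin{lemma}\label{L5.3}
Let $x_j=H_{0j}/H_{00}$. Then
\begin{equation}\label{rank1}
H_{ij}=x_jH_{i0}\qquad\qquad d\nu_{ij}=x_j\,\ol{x_i}\,d\nu_{00}
\end{equation}
At $\infty$, $x_j/z^j$ has a finite positive limit.
\end{lemma}

\begin{proof}
For $z$ outside the support of $\mu$, let
\[
q_m(z)=\int\frac{\ol{p_m(\zeta)}}{z-\zeta}\,d\mu(\zeta)\qquad C^{(n)}_{ij}(z)=\int\frac{p_{n+j}(\zeta)\,\ol{p_{n+i}(\zeta)}}{z-\zeta}\,d\mu(\zeta)
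\]
By \eqref{push}, \eqref{diff}, and Cauchy's theorem, $C^{(n)}_{ij}$ converges to $H_{ij}$ minus its polynomial part at $\infty$. On the other hand, $(p_m(z)-p_m(\zeta))/(z-\zeta)$ is a polynomial in $\zeta$ of degree $m-1$ with leading coefficient $\kappa_m$. So orthogonality gives
\[
p_{n+j}q_{n+i}=C^{(n)}_{ij}\quad(i\geq j)\qquad\quad p_{n+j}q_{n+j-1}=C^{(n)}_{j-1,j}+a_{n+j}^{-1}
\]
In view of \eqref{Hlead},
\begin{equation}\label{pq}
p_{n+j}\,q_{n+i}\to H_{ij}\qquad(i\geq j-1)
\end{equation}
locally uniformly on $\bbC\setminus K$. It follows that
\begin{equation}\label{minor}
H_{j,j-1}H_{j-1,j}=H_{jj}H_{j-1,j-1}
\end{equation}

At almost every point of $\Sigma$, the matrix $(d\nu_{ij}/d\rho)$ is the Gram matrix of a sequence of vectors. These vectors are nonzero, since $H_{jj}\not\equiv0$. By \eqref{minor}, consecutive vectors give equality in the Schwarz inequality. So all of them are parallel, and the matrix has rank one. Thus $H_{ij}H_{00}=H_{i0}H_{0j}$ on $\Sigma$, and so on $\Omega$. Together with $\nu_{i0}=\ol{\nu_{0i}}$, this proves \eqref{rank1}. Finally, $x_0=1$, and by \eqref{Hlead}, $x_j/x_{j-1}=H_{j-1,j}/H_{j-1,j-1}\sim z/\hat a_j$.
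\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For $\lambda\in\Omega\setminus\{\infty\}$, let $d(\lambda)\geq0$ be the largest order of a pole at $\lambda$ of any of the $x_j$. By \eqref{rank1}, every $H_{i0}$ vanishes at $\lambda$ to order at least $d(\lambda)$. In particular, $\sum_\lambda d(\lambda)\leq\ell$. Let $b$ be the multivalued Blaschke product on $\Omega$ with a zero of order $d(\lambda)$ at each $\lambda$.

In the circular model, $d\nu_{00}/d\rho$ is real analytic with finitely many zeros. So there is a multivalued outer function, $E$, with $\abs E^2\,d\rho=d\nu_{00}$. Put $e_j=x_jbE$, with the phase chosen so that $e_0(\infty)>0$. Let $\chi$ be the common character of the $e_j$. By \eqref{rank1},
\begin{equation}\label{ee}
d\nu_{ij}=e_j\,\ol{e_i}\,d\rho
\end{equation}

The function $\Phi^{-j}e_j$ has no poles in $\Omega$ and is positive at $\infty$. It belongs to the Smirnov class and has norm one in $L^2(\rho)$. Hence it is a unit vector in $H^2(\chi\chi_0^{-j})$. Let $f$ be any element of this space with $f(\infty)=0$. By \eqref{ee} and \eqref{diff},
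\begin{equation}\label{cauchy}
\int_\Sigma f\,\ol{\Phi^{-j}e_j}\,d\rho=\int_\Sigma\frac{\Phi^jf}{e_0}\,d\nu_{j0}=\frac1{2\pi i}\int_\Sigma\frac{\Phi^jf}{E}\,\frac{H_{j0}}{b}\,dz
\end{equation}
The last integrand is single-valued, has no poles in $\Omega\setminus\{\infty\}$, and is $O(z^{-2})$ at $\infty$. It is in the Smirnov class near $\Sigma$ and has integrable boundary values, so it is of class $H^1$. By Cauchy's theorem, \eqref{cauchy} vanishes.

Thus $\Phi^{-j}e_j=k_{\chi\chi_0^{-j}}$, that is, $e_j=e_j^\chi$. Now \eqref{main} follows from \eqref{push} and \eqref{ee}.
\end{proof}

\section{Ratio Asymptotics and Zeros}\label{s6}

\begin{proof}[Proof of Theorem~\ref{T2}]
Consider a subsequence as in Section~\ref{s5}. By \eqref{pq},
\[
\frac{p_{n+1}}{p_n}=\frac{p_{n+1}q_n}{p_nq_n}\to\frac{H_{01}}{H_{00}}=\frac{e_1^\chi}{e_0^\chi}
\]
locally uniformly away from the zeros of $H_{00}$, of which there are at most $\ell$. The limits of $p_nq_n$ and $p_{n+1}q_n$ are determined by \eqref{main}. So the same conclusion holds along any sequence for which \eqref{main} holds, and (i) follows.

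Since $p_nq_n\to H_{00}$, Hurwitz's theorem gives (ii) along the subsequence. Every sequence has such a subsequence, so (ii) holds in general.

By \eqref{split} and Theorem~\ref{T4.2}, $p_n$ is within $o(1)$ of $\calH_\ac+\sigma\calH_\ac$. This gives (iii).

In (iv), $\chi_0^q=1$, so $e_q^\chi=\Phi^qe_0^\chi$ for every $\chi$. The function $H_{qq}$ is the Cauchy transform of a probability measure on $K$, so it has no zeros outside the convex hull of $K$. There, by \eqref{pq} and \eqref{rank1},
\[
p_n/p_{n+q}\to H_{q0}/H_{qq}=1/x_q=\Phi^{-q}
\]
The limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
Here $\ell=0$, $\Gamma^*$ is trivial, and $e_j=\Phi^j$. So all subsequences have the same limit, and there are no exceptional points in Theorem~\ref{T2}(i). Comparing leading coefficients gives $a_n\to\ca(K)$. The last claim is \eqref{main} with $i=j=0$.
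\end{proof}

\section{Mass Points}\label{s7}

\begin{proof}[Proof of Theorem~\ref{T4}]
We may suppose that every point of $X$ is an atom of $\mu$. Let $\wti X\subset\calS$ be the preimage of $X$. Define $\wti\mu$, $P_{m,n}$, $\varphi_{m,n}$, and $Q_k$ as before. Three parts of the argument need attention.

\smallskip
\emph{Step 1: The range of $P_\infty$.} Mergelyan's theorem applies to $K\cup X$. So $\Ran P_\infty$ contains all functions that are continuous on $\wti K\cup\wti X$ and analytic in the interior. In particular, it contains $L^2(\wti X,\wti\mu)$. It therefore also contains the functions of Lemma~\ref{L2.1}, extended by zero. Hence the proof of Lemma~\ref{L4.1} is unchanged.

\smallskip
\emph{Step 2: Extending $T_L$.} We extend $T_L$ to $\wti X$ so that $\abs{T_L}\leq1$ and Proposition~\ref{P3.3}(ii) still holds. Fix $L$, and write $F=F_L$ and $O=1+u_L$. Near each branch point, use a coordinate $\tau$, proportional to $\sqrt{z-z_i}$, in which $\Sigma$ is tangent to the real axis. By hypothesis, for some $0<\gamma<1$, the points of $\wti X$ near $\tau=0$ lie in the cone $\abs{\Ima\tau}\geq\gamma\abs\tau$.

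For small $\delta>0$, let $Y$ be the finite set of points of $\wti X$ outside the disks $\abs\tau<\delta$. Put $Z=(\wti K\cup\wti X)\setminus Y$. In each of these coordinates, choose a cutoff $0\leq\vartheta\leq1$ with $\abs{\nabla\vartheta}\leq C/\abs\tau$ such that
\begin{itemize}
\item $\vartheta=1$ where $\abs{\Ima\tau}\geq\gamma\abs\tau/2$ and $\abs\tau\leq2\delta$;
\item $\vartheta=0$ where $\abs{\Ima\tau}\leq\gamma\abs\tau/4$ or $\abs\tau\geq3\delta$.
\end{itemize}
Modify $O$ near the branch points by setting
\begin{equation}
O'=(1-\vartheta)O+\vartheta\,O(0)\bigl(1+iR\,\tau\sgn\Ima\tau\bigr)
\end{equation}
Then $O'$ is Lipschitz and, for small $\delta$, equals $O$ on $\wti K$. At the points of $Z\cap\wti X$,
\[
\abs{O'F}^2\leq(1+C_L\abs\tau)\bigl(1-2R\gamma\abs\tau+R^2\abs\tau^2\bigr)
\]
This is at most one if first $R=R(L)$ is large and then $\delta$ is small. We set $T_L=O'F$ on $Z$ and $T_L=0$ on $Y$.

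Where $\vartheta\neq1$, the distance to $Z$ is at least a fixed multiple of the distance to $\wti K$. Where $\nabla\vartheta\neq0$, it is at least a fixed multiple of $\abs\tau$, and the term of $\db O'$ that contains $\db\vartheta$ is bounded by a constant $C_L$. Therefore
\begin{equation}\label{modif}
\iint\frac{\abs{\db O'}}{\dist(\,\cdot\,,Z)}\leq C\iint\frac{\abs{\db u_L}}{\dist(\,\cdot\,,\wti K)}+C_L\delta
\end{equation}
with $C$ independent of $L$ and $\delta$. Choose $\delta=\delta(L)$ so small that $C_L\delta\leq1/L$ and $\sup_Z\abs F\leq1+\sup_{\wti K}\abs F$.

Let $1_Y$ be the indicator of $Y$, and let $P^0_{m,n}$ project onto the functions in $\calL(m,n)$ that vanish on $Y$. Then $P_{m,n}-P^0_{m,n}$ projects onto the range of $P_{m,n}1_Y$. By Step~1, $P_{m,n}1_Y\to1_Y$ in norm. Since $Y$ is finite, $\norm{P_{m,n}-P^0_{m,n}-1_Y}_1\to0$. As $T_L1_Y=0$, we obtain
\[
\norm{P_{m,n}^\perp T_LP_{m-L,n}}_1\leq\norm{(P^0_{m,n})^\perp(O'-1)P^0_{m,n}}_1\,\sup_Z\abs F+o(1)
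\]
The proof of Lemma~\ref{L3.2} applies to $P^0_{m,n}$ on $L^2(Z,\wti\mu)$, with $Z$ in place of $\supp\wti\mu$. So \eqref{modif} and \eqref{usmall} give $\veps_L\to0$. Theorem~\ref{T4.2} follows as before.

\smallskip
\emph{Step 3: The functions $f_L$.} These need not be uniformly bounded on $\wti X$, which affects the second term in \eqref{three}. However, $f_L$ is continuous and $\wti X$ accumulates only on $\wti K$. So multiplication by $f_L$ is a compact perturbation of an operator of norm $\sup_{\wti K}\abs{f_L}$. The vectors $P_{n-L,n}^\perp T_L^*\xi_n$ tend weakly to zero, because $\xi_n$ does and $P_{n-L,n}$ converges strongly. Hence our bound on the $\limsup$ of \eqref{three} remains valid, and so does Proposition~\ref{P4.3}.

\smallskip
Section~\ref{s5} now applies, with \eqref{push} valid for continuous $f$ on $K\cup X$. The only change is that \eqref{pq} is obtained for large $\abs z$. This is enough for \eqref{minor}, by analytic continuation.
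\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} J.~Avron, R.~Seiler, and B.~Simon, \textit{The index of a pair of projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.

\bibitem{BL} M.~Bello Hern\'andez and G.~L\'opez Lagomasino, \textit{Ratio and relative asymptotics of polynomials orthogonal on an arc of the unit circle}, J. Approx. Theory \textbf{92} (1998), 216--244.

\bibitem{BRZ} J.~Breuer, E.~Ryckman, and M.~Zinchenko, \textit{Right limits and reflectionless measures for CMV matrices}, Comm. Math. Phys. \textbf{292} (2009), 1--28.

\bibitem{CSZ} J.~S.~Christiansen, B.~Simon, and M.~Zinchenko, \textit{Finite gap Jacobi matrices, I. The isospectral torus}, Constr. Approx. \textbf{32} (2010), 1--65.

\bibitem{DKS} D.~Damanik, R.~Killip, and B.~Simon, \textit{Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. \textbf{171} (2010), 1931--2010.

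\bibitem{Den} S.~A.~Denisov, \textit{On Rakhmanov's theorem for Jacobi matrices}, Proc. Amer. Math. Soc. \textbf{132} (2004), 847--852.

\bibitem{Dom} J.~Dombrowski, \textit{Quasitriangular matrices}, Proc. Amer. Math. Soc. \textbf{69} (1978), 95--96.

\bibitem{Dyn} E.~M.~Dyn'kin, \textit{The pseudoanalytic extension}, J. Anal. Math. \textbf{60} (1993), 45--70.

\bibitem{Fis} S.~D.~Fisher, \textit{Function Theory on Planar Domains}, Wiley, New York, 1983.

\bibitem{MNT} A.~M\'at\'e, P.~Nevai, and V.~Totik, \textit{Asymptotics for the ratio of leading coefficients of orthonormal polynomials on the unit circle}, Constr. Approx. \textbf{1} (1985), 63--69.

\bibitem{Pel} V.~V.~Peller, \textit{Hankel Operators and Their Applications}, Springer, New York, 2003.

\bibitem{Rakh} E.~A.~Rakhmanov, \textit{On the asymptotics of the ratio of orthogonal polynomials}, Math. USSR Sb. \textbf{32} (1977), 199--213; II, \textbf{46} (1983), 105--117.

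\bibitem{Rem} C.~Remling, \textit{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. \textbf{174} (2011), 125--171.

\bibitem{Roy} H.~L.~Royden, \textit{The boundary values of analytic and harmonic functions}, Math. Z. \textbf{78} (1962), 1--24.

\bibitem{SaSt} E.~B.~Saff and N.~Stylianopoulos, \textit{Asymptotics for Hessenberg matrices for the Bergman shift operator on Jordan regions}, Complex Anal. Oper. Theory \textbf{8} (2014), 1--24.

\bibitem{Sim1} B.~Simanek, \textit{A new approach to ratio asymptotics for orthogonal polynomials}, J. Spectr. Theory \textbf{2} (2012), 373--395.

\bibitem{Sim2} B.~Simanek, \textit{Ratio asymptotics, Hessenberg matrices, and weak asymptotic measures}, Int. Math. Res. Not. (2014), 6798--6825.

\bibitem{SiSp} B.~Simon and T.~Spencer, \textit{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. \textbf{125} (1989), 113--125.

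\bibitem{SY} M.~Sodin and P.~Yuditskii, \textit{Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. \textbf{7} (1997), 387--435.

\bibitem{StT} H.~Stahl and V.~Totik, \textit{General Orthogonal Polynomials}, Cambridge University Press, Cambridge, 1992.

\bibitem{Voi} D.~Voiculescu, \textit{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory \textbf{2} (1979), 3--37.

\bibitem{Widom} H.~Widom, \textit{Extremal polynomials associated with a system of curves in the complex plane}, Adv. in Math. \textbf{3} (1969), 127--232.

\end{thebibliography}

\end{document}
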